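\documentclass[11pt]{amsart}
\usepackage{mathptmx}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\alg}[1]{\mathfrak{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title{Quantizable Points and the Orbit Method in Low Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Willwacher found a Poisson structure on $\RR^5$ with a zero at which Kontsevich's star product has no character. Allowing roots of the deformation parameter, we prove the following.
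\begin{enumerate}
\item At an isolated zero of multiplicity $\mu$ in dimension three, every star product has a character, and it has at most $\mu$ simple modules of each finite dimension. A generic star product has exactly $\mu$. These modules are located by a Bohr--Sommerfeld rule with no quantum corrections. The rule also decides when the associated quantized surface singularity is a simple algebra.
\item In dimension at most four, every zero of every Poisson structure can be quantized to a character of Kontsevich's star product. Thus the dimension five is optimal.
\item If the dimension is unrestricted, the existence of a finite dimensional module is undecidable.
\end{enumerate}
\end{abstract}
\maketitle

\section*{A short route through the paper}
\begin{enumerate}
\item The results are Theorems \ref{thm:orbit}, \ref{thm:four} and \ref{thm:undec}.
\item Their statements use Definition \ref{def:module} and the polynomial \eqref{equ:P}, which is illustrated in Example \ref{ex:An}.
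\item The central step of the proof is Proposition \ref{prop:deform}.
\end{enumerate}

\section{Introduction}

Let $\pi$ be a Poisson structure on $\RR^n$ with $\pi(0)=0$, and let
\[
a\star b=ab+\tfrac{\epsilon}{2}\{a,b\}+O(\epsilon^2)
\]
be a star product. Only Taylor series at the origin will matter, so we put
\[
\cO=\CC[[x^1,\dots,x^n]],\qquad A=(\cO[[\epsilon]],\star).
\]
Let $K=\bigcup_N\CC((\epsilon^{1/N}))$ be the algebraic closure of $\CC((\epsilon))$.

\begin{defi}\label{def:module}
A \emph{module at $0$} of dimension $d\geq1$ is the space $K^d$ together with a $\CC[[\epsilon]]$-algebra homomorphism
\[
\rho:A\to\Mat_d(\CC[[\epsilon^{1/N}]])
\]
for some $N$. Isomorphisms and submodules are taken over $K$. If $d=1$ we call $\rho$ a \emph{character}.
\end{defi}

For $d=N=1$ this is a quantization of the evaluation map $ev_0$ in the sense of \cite{W}. Cattaneo and Felder \cite{CF1,CF2} constructed such a quantization provided that a certain series of graphs, the anomaly, vanishes. Willwacher \cite{W} computed the first term of this series and showed that it obstructs the existence of a character for a Poisson structure on $\RR^5$. This leaves the following problem.

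\vspace{3mm}
\textbf{Question:} Which modules does a star product have at a zero, and can they be read off from the Poisson geometry?
\vspace{3mm}

In dimension three the answer is known for special families. The basic one is $U(\alg{sl}_2)$. For the quantized Kleinian singularities it is due to Bavula \cite{Ba} and Hodges \cite{Ho} in type $A$, and to Crawley-Boevey and Holland \cite{CBH} in general. Etingof and Ginzburg \cite{EG} studied the algebras attached to simple elliptic singularities. To my recollection, the expectation that the Milnor number counts their generic simple modules goes back to that work and to Rains. Motivic counts for several explicit algebras are in \cite{CMPS}. These works use a grading, a root system or explicit relations. We treat all isolated zeros and all star products.

Some of our ideas have earlier sources. The use of traces to confine modules to the zeros of $\pi$ is taken from \cite{ES}. Lemma \ref{lem:weights} extends the power counting argument of Cattaneo and Felder recorded in \cite{W}. The observation on codimension two in section \ref{sec:generic} was made for threefolds by Polishchuk \cite{Po}. The alternative in section \ref{sec:curve} is obtained by Arnold's method \cite{Ar}, and it has a three dimensional precursor in \cite{LMPZ}.

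\subsection{Kontsevich's Product}\label{sec:kont}
Let $k\supset\CC$ be an algebraically closed field and $\pi$ a Poisson structure on $k[[x]]$, possibly depending on formal parameters. We write $A_\pi=(k[[x,\hbar]],\star)$ for Kontsevich's algebra with deformation parameter $\hbar$. The tangent map of the formality morphism restricts on functions to an operator $\cD=\mathrm{id}+O(\hbar)$. Both $\star$ and $\cD$ are sums over graphs. Hence they commute with Taylor expansion at another point and with specialization of parameters. We use the following facts.

\begin{enumerate}
\item[(K1)] Every star product on $\RR^n$ is equivalent to the Kontsevich product, with $\hbar=\epsilon$, of a formal Poisson structure $\pi_\epsilon=\pi+\epsilon\pi_1+\cdots$ \cite{K}.
\item[(K2)] $\cD$ maps Casimir functions to central elements. If $\pi$ is linear, then $A_\pi$ is the completed enveloping algebra with relations $[x^i,x^j]=\hbar\pi^{ij}$, and on Casimirs $\cD$ is the Duflo isomorphism \cite[\S8]{K}.
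\item[(K3)] If $\pi(0)=0$, a formal change of coordinates induces a continuous isomorphism of the algebras $A_\pi$ which respects $\cD$ on Casimirs. See Appendix \ref{app:coord}.
\item[(K4)] If $\pi(0)=0$, there is a $k[[\hbar]]$-linear map $A_\pi\to k[[\hbar]]$ which kills commutators and equals $ev_0$ modulo $\hbar$. Indeed, Shoikhet's formality theorem for chains \cite{Sh} gives an operator $\mathrm{id}+O(\hbar)$ that takes star commutators to functions of the form $\iota_\pi d\beta$. Compose it with $ev_0$.
\end{enumerate}

\subsection{The Period Polynomial}\label{sec:period}
Let $n=3$. We call the zero \emph{isolated of multiplicity $\mu$} if
\[
\mu=\dim\cO/(\pi^{12},\pi^{23},\pi^{31})<\infty .
\]
Assume this, and let $\pi_\epsilon$ be any formal Poisson structure extending $\pi$. It need not vanish at $0$. By Malgrange's theorem (Appendix \ref{app:malgrange}) we can choose a unit $u$ and an element $f$ of $\cO[[\epsilon]]$, with $f|_{x=0}=0$, such that
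\begin{equation}\label{equ:jac}
\pi_\epsilon^{12}=u\,\partial_3f,\qquad \pi_\epsilon^{23}=u\,\partial_1f,\qquad \pi_\epsilon^{31}=u\,\partial_2f .
\end{equation}
Thus $\mu$ is the Milnor number of $f_0=f|_{\epsilon=0}$, and every isolated hypersurface singularity in three variables occurs. The element $\Psi=\cD(f)$ is central in $A$.

We unfold $f$ by linear terms. Put
\[
S=\CC[[\epsilon,t_1,t_2,t_3]],\qquad f_t=f-\sum t_ix^i,\qquad J=(\partial_1f_t,\partial_2f_t,\partial_3f_t)\subset S[[x]],
\]
and let $\pi_t$ be the bracket \eqref{equ:jac} with $f_t$ in place of $f$. The ring $C=S[[x]]/J\cong\CC[[\epsilon,x]]$ is a domain, and it is free of rank $\mu$ over $S$. Let $\Omega$ be an algebraic closure of $\Frac S$. The $\mu$ embeddings $p:C\to\Omega$ over $S$ are the critical points of $f_t$. They are nondegenerate because $\Frac C$ is separable over $\Frac S$.

So the linear part of $\pi_t$ at $p$ is $\alg{sl}_2$. By formal linearization \cite[Theorem 6.1]{We} there are coordinates $e_+,e_-,h$ at $p$, defined over $\Omega$, with $\{h,e_\pm\}=\pm2e_\pm$ and $\{e_+,e_-\}=h$. The Casimir $f_t$ is then an even power series
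\[
f_t=c_p(s),\qquad s^2=h^2+4e_+e_- .
\]
Geometrically, $c_p(s)$ is the level of $f_t$ on which the cycle vanishing at $p$ has symplectic period $2\pi is$. One has
\begin{equation}\label{equ:hess}
c_p(s)=f_t(p)-\tfrac18\,u(p)^2\det(\partial_i\partial_jf)(p)\,s^2+O(s^4).
\end{equation}
Indeed, the coefficient of $s^2$ on the right does not depend on the coordinates, and the formula is immediate in the coordinates $e_\pm,h$. Define
\begin{equation}\label{equ:P}
P_t(c,s)=\prod_p\bigl(c-c_p(s)\bigr).
\end{equation}
We show in section \ref{sec:family} that $P_t\in S[[s]][c]$, so no poles appear when critical points collide. Its value $P(c,s)$ at $t=0$ is the \emph{period polynomial}. It is defined in purely classical terms.

\begin{ex}\label{ex:An}
Let $u=1$ and $f=xy+Q(z)$. A vanishing cycle on the level $c$ lies over a path joining two roots of $Q(z)=c$, and its period is $2\pi i$ times their difference. Hence the roots of $P(\cdot,s)$ are the values $Q(z)$ at the $\mu$ small solutions of $\bigl(Q(z+s)-Q(z)\bigr)/s=0$.
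\end{ex}

\section{Statement of the Main Theorems}

By (K1), the first theorem applies to every star product quantizing $\pi$.

\begin{thm}\label{thm:orbit}
Let $n=3$, let $0$ be an isolated zero of $\pi$ of multiplicity $\mu$, and let $A$ be the Kontsevich algebra of any formal Poisson structure extending $\pi$. For every $d\geq1$ there are semisimple $d$-dimensional modules $V_{d,1},\dots,V_{d,\mu}$ at $0$, not necessarily distinct, with the following properties.
\begin{enumerate}
\item Every simple $d$-dimensional module at $0$ is isomorphic to some $V_{d,j}$.
\item $\Psi$ acts on $V_{d,j}$ by a scalar $c_{d,j}$, and
\begin{equation}\label{equ:BS}
\prod_{j=1}^{\mu}(c-c_{d,j})=P(c,d\epsilon).
\end{equation}
\item Let $c\in K$ have positive order in $\epsilon$. The algebra $A_c=(A\otimes_{\CC[[\epsilon]]}K)/(\Psi-c)$ is simple if and only if $P(c,d\epsilon)\neq0$ for all $d\geq1$. Otherwise, the least $d\geq 1$ with $P(c,d\epsilon)=0$ is the least dimension of a module at $0$ on which $\Psi=c$.
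\item Fix $M\geq1$ and replace $f$ by $f-\epsilon^M\sum a_ix^i$, where $a\in\CC^3$ avoids a suitable countable union of hypersurfaces. Then there are exactly $\mu$ simple modules at $0$ in every dimension $d\geq1$.
\end{enumerate}
\end{thm}

\begin{rem}
The zeros of the Poisson structure lie on the levels $P(c,0)=0$, whereas the characters lie on the levels $P(c,\epsilon)=0$. So a character corresponds to a vanishing sphere of period $2\pi i\epsilon$ rather than to a point. This describes the effect of the anomaly on the Casimir to all orders.
\end{rem}

\begin{thm}\label{thm:four}
If $n\leq4$, the Kontsevich star product of any Poisson structure on $\RR^n$ vanishing at $0$ has a character at $0$. For every $n\geq5$ there is a Poisson structure vanishing at $0$ whose Kontsevich star product has no module at $0$ of any dimension.
\end{thm}

The second assertion uses Willwacher's example.

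\begin{thm}\label{thm:undec}
Consider formal Poisson structures $\pi_\epsilon$ with coefficients in $\mathbb{Q}[x^1,\dots,x^n,\epsilon]$ and $\pi_\epsilon(0)=0$, for arbitrary $n$. No algorithm decides whether the Kontsevich star product of $\pi_\epsilon$ has a module at $0$.
\end{thm}

\begin{rem}
Roots of $\epsilon$ are needed in Theorem \ref{thm:orbit}, as one sees from Example \ref{ex:An} with $Q=z^3-\epsilon z$. We leave open whether they are needed in Theorem \ref{thm:four}. When the scalars $c_{d,j}$ coincide for different $d$, Theorem \ref{thm:orbit} does not say in general which $V_{d,j}$ remain simple.
\end{rem}

\section{The Proof in Dimension Three}\label{sec:three}

We will deform each simple module along the unfolding until it sits at a nondegenerate critical point, where it is a representation of $\alg{sl}_2$. Everything in this section remains valid if $\CC$ is replaced by an algebraically closed extension field.

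\subsection{Generators and Relations}\label{sec:rel}
For the moment let $n$ be arbitrary. Let $\pi$ be a Poisson structure, possibly with formal parameters, whose coefficients have no constant term. Give the $x^i$ and the parameters degree $1$, and $\hbar$ degree $2$. The $\hbar^j$-term of the star product raises the degree by at least $j$. So $A_\pi$ is a complete filtered ring whose associated graded ring is a commutative polynomial ring. In particular $A_\pi$ is local and noetherian, and its ideals are closed.

Let $\cF$ be the ring of noncommutative power series in the $x^i$, with $\hbar$ and the parameters central. The completed tensor product $\cF^e=\cF\hat\otimes\cF^{op}$ acts on it by $(a\otimes b)\cdot c=acb$. The map $\cF\to A_\pi$ is onto. Choose lifts $q^{ij}=-q^{ji}\in\cF$ of $\hbar^{-1}[x^i,x^j]_\star$ and put
\[
r^{ij}=[x^i,x^j]-\hbar q^{ij}.
\]
The leading term of $r^{ij}$ is $[x^i,x^j]$. By successively removing leading terms one sees that the kernel of $\cF\to A_\pi$ is $\sum\cF^e\cdot r^{ij}$.

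Since $A_\pi$ has no $\hbar$-torsion, the Jacobi identity for commutators gives
\begin{equation}\label{equ:syz}
[x^i,q^{jl}]+[x^j,q^{li}]+[x^l,q^{ij}]=\sum_{a<b}\theta^{ijl}_{ab}\cdot r^{ab},\qquad \theta^{ijl}_{ab}\in\cF^e .
\end{equation}
We choose $\theta$ as follows. Expand the left side by the Leibniz rule and substitute $[x^a,x^b]=r^{ab}+\hbar q^{ab}$. The terms containing $r$ give $\theta$ modulo $\hbar$. The remainder is $\hbar$ times an element of the kernel.

\subsection{Nondegenerate Critical Points}
Return to the setting of section \ref{sec:period}. We keep $\hbar$ independent of $\epsilon$ and put
\[
R=S[[\hbar]],\qquad \bA=A_{\pi_t}=(R[[x]],\star),\qquad \Psi=\cD(f_t).
\]
The algebra $A$ is obtained by setting $t=0$ and $\hbar=\epsilon$. Fix $d\geq1$.

\begin{lemma}\label{lem:nilp}
Let $\kappa$ be an algebraically closed field, and let $\kappa[[\varpi]]$ be an $R$-algebra in which $\hbar$ is a nonzero multiple of $\varpi$. Let $\rho:\bA\to\Mat_d(\kappa[[\varpi]])$ be an $R$-algebra homomorphism. Then $\rho(J^d)\equiv0$ modulo $\varpi$, and $\rho(J^l)\to0$ as $l\to\infty$.
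\end{lemma}
\begin{proof}
Modulo $\varpi$ we get a representation of the commutative algebra $S[[x]]\otimes_S\kappa$. Make it triangular. Let $\chi_j$ be its distinct diagonal characters, with multiplicities $m_j>0$ and kernels $\alg{m}_j$. Since $\tr\rho(\hbar^{-1}[a,b]_\star)=0$, we have
\[
\sum_j m_j\,\chi_j(\{a,b\})=0\qquad\text{for all }a,b\in S[[x]]\otimes_S\kappa .
\]
Replace $a$ by $ea$, where $e\equiv1$ modulo $\alg{m}_i^2$ and $e\in\alg{m}_j^2$ for $j\neq i$. This gives $\chi_i(\{a,b\})=0$. The brackets generate $J$, so $J$ acts by strictly triangular matrices.

Suppose next that $\rho(J^l)\equiv0$ modulo $\varpi^m$. Write $a\star b=\sum\hbar^jB_j(a,b)$, and let $l'$ bound the orders of $B_1,\dots,B_m$. For $a\in J^d$ and $b\in J^{l+l'}$, every term on the right of
\[
ab=a\star b-\sum_{j\geq1}\hbar^jB_j(a,b)
\]
acts by zero modulo $\varpi^{m+1}$. The second claim follows by induction.
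\end{proof}

\begin{lemma}\label{lem:morse}
For each critical point $p$ there is an $R$-algebra homomorphism $\rho_p:\bA\to\Mat_d(\Omega[[\hbar]])$ which is absolutely irreducible over the fraction field and satisfies
\[
\rho_p(x^i)\equiv p(x^i)\cdot1\mod\hbar,\qquad\rho_p(\Psi)=c_p(d\hbar)\cdot1 .
\]
Every absolutely irreducible $R$-algebra homomorphism $\rho:\bA\to\Mat_d(\Omega[[\hbar^{1/N}]])$ is conjugate over the fraction field to exactly one $\rho_p$.
\end{lemma}
\begin{proof}
Taylor expansion at $p$ maps $\bA$ to a Kontsevich algebra $A_p=(\Omega[[\xi,\hbar]],\star)$. By (K2) and (K3), $A_p$ is the completed enveloping algebra of $\alg{sl}_2$, and $\Psi$ becomes the Duflo image of $c_p(s)$. Define $\rho_p$ by letting $e_\pm,h$ act as $\hbar$ times the $d$-dimensional irreducible representation. The Duflo image of $s^2$ is
\[
h^2+2(e_+e_-+e_-e_+)+\hbar^2 ,
\]
and it acts by $d^2\hbar^2$. This proves the first statement.

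The critical points are nondegenerate, so
\[
(S[[x]]/J^l)\otimes_S\Omega\cong\prod_p\Omega[[\xi]]/(\xi)^l .
\]
By Lemma \ref{lem:nilp}, $\rho$ therefore extends to a continuous representation of $\prod_pA_p$. Being irreducible, it factors through one $A_p$. By continuity it is determined by the action of $e_\pm/\hbar$ and $h/\hbar$, and this action is an irreducible representation of $\alg{sl}_2$. Hence $\rho$ is conjugate to $\rho_p$. The point $p$ is recovered from $\tr\rho(x^i)$.
\end{proof}

\subsection{The Space of Traces}
Let $T_0$ be the ring of conjugation invariant polynomials on the space of triples $(X^1,X^2,X^3)$ of $d\times d$ matrices. Let $\TT_0$ be the ring of equivariant matrix valued polynomials. We use the following results of Artin and Procesi \cite{Art,Pr}. The ring $T_0$ is a graded domain of dimension $2d^2+1$, generated by finitely many traces of words. The ring $\TT_0$ is a finite $T_0$-module and is generated as an algebra by the $X^i$. Over the open set of irreducible triples it is an Azumaya algebra of rank $d^2$.

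Let $T$ and $\TT$ be the completions of $R\otimes T_0$ and $R\otimes\TT_0$ with respect to the grading. Then $T$ is a complete noetherian local domain with
\begin{equation}\label{equ:dimT}
\dim T=\dim R+2d^2+1 .
\end{equation}
The substitution $x^i\mapsto X^i$ defines a map $\cF\to\TT$ and a $T$-linear action of $\cF^e$ on $\TT$.

\begin{lemma}\label{lem:unique}
Two $R$-algebra homomorphisms out of $\cF$ with images finite over $R$ are equal if they agree on the $x^i$. The same holds for $T$ and the traces of words.
\end{lemma}
\begin{proof}
The image $E$ of the pair of homomorphisms is a finite local $R$-algebra. The radical of $E/\alg{m}_RE$ is nilpotent, so this algebra is generated by the stated elements. By Nakayama's lemma, so is $E$.
\end{proof}

Call a prime $\alg{p}\subset T$ \emph{admissible} if $\hbar\notin\alg{p}$, if $\alg{p}$ lies over the set of irreducible triples, and if the $r^{ij}$ vanish in the central simple algebra $\TT\otimes_T\Frac(T/\alg{p})$. The map from $\cF$ to this algebra then factors through $\bA$.

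A simple $d$-dimensional module $V$ at $0$ gives an admissible prime $\alg{p}_V$. Indeed, since $\cO$ is local, the $x^i$ act by commuting nilpotent matrices modulo $\epsilon^{1/N}$. So we may evaluate $T$ and $\TT$ on the matrices $\rho(x^i)$. By Lemma \ref{lem:unique} the resulting action of $\cF$ is the given one. We let $\alg{p}_V$ be the kernel of the evaluation on $T$.

Conversely, let $\alg{p}$ be admissible, and let $T/\alg{p}\to\kappa[[\varpi]]$ be an injection with $\kappa$ algebraically closed. The central simple algebra splits over $\kappa((\varpi))$, and the finite $T$-algebra $\TT$ preserves a lattice. We obtain an absolutely irreducible representation
\begin{equation}\label{equ:lattice}
\bA\to\Mat_d(\kappa[[\varpi]])
\end{equation}
whose traces are given by the injection.

\begin{lemma}\label{lem:finite}
If $\alg{p}$ is admissible, then $T/\alg{p}$ is finite over $R$.
\end{lemma}
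\begin{proof}
Let $\alg{q}$ be a prime containing $\alg{p}$ and $\alg{m}_R$. The noetherian local domain $(T/\alg{p})_{\alg{q}}$ is dominated by a discrete valuation ring, which we enlarge to some $\kappa[[\varpi]]$. Apply Lemma \ref{lem:nilp} to \eqref{equ:lattice}. As the zero is isolated, $J+\alg{m}_SS[[x]]$ contains a power of $(x)$. So the $x^i$ act by commuting nilpotent matrices modulo $\varpi$, and the traces of all nonempty words lie in $\alg{q}$. Thus $\alg{q}$ is the maximal ideal. It follows that $T/(\alg{p}+\alg{m}_RT)$ is finite dimensional, and completeness gives the claim.
\end{proof}

\subsection{Every Simple Module Deforms}

\begin{prop}\label{prop:deform}
Every admissible prime $\alg{p}$ contains an admissible prime $\alg{P}$ with $\alg{P}\cap R=0$.
\end{prop}
\begin{proof}
Write $r=(r_1,r_2,r_3)=(r^{23},r^{31},r^{12})$. This is an element of $\TT_{\alg{p}}^3$, a free $T_{\alg{p}}$-module of rank $3d^2$. Let $\alg{a}\subset\alg{p}T_{\alg{p}}$ be the ideal generated by its coordinates. We claim that $2d^2+1$ of them suffice.

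By \eqref{equ:syz} and the Jacobi identity in $\cF$ there are $\theta_i\in\cF^e$ with
\begin{equation}\label{equ:delta}
\sum_i\delta_i\cdot r_i=0,\qquad\delta_i=x^i\otimes1-1\otimes x^i+\hbar\theta_i .
\end{equation}
The $\delta_i$ define a $T$-linear map $\delta:\TT^3\to\TT$. We bound its rank on the geometric fibre $E\cong\Mat_d$ of $\TT$ at $\alg{p}$.

The image of $\TT$ in $E$ is a finite, hence complete, $T$-module, and $\bA$ maps to it continuously. So the action of $\cF^e$ on $E$ factors through $\bA^e=\bA\hat\otimes_R\bA^{op}$. Modulo $\hbar$ this ring is $S[[x,y]]$, and $\delta_i=x^i-y^i$. By successive approximation in $\hbar$,
\[
\bA^e=\bA\otimes1+\sum_i\delta_i\bA^e .
\]
In particular there are $a_j\in\bA$ with $1\otimes x^j-a_j\otimes1\in\sum_i\delta_i\bA^e$.

Let $Y\in E$ be orthogonal to the image of $\delta$ for the trace form. Then $\tr\bigl(Y(UX^j-a_jU)\bigr)=0$ for all $U\in E$, which means that $X^jY=Ya_j$. So the image of $Y$ is stable under the $X^j$, and $Y$ is zero or invertible. Over an algebraically closed field, a linear space of such matrices has dimension at most one. Hence $\delta$ has a minor of size $d^2-1$ which is invertible in $T_{\alg{p}}$. Equation \eqref{equ:delta} now expresses $d^2-1$ coordinates of $r$ through the other $2d^2+1$. This proves the claim.

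Let $\alg{P}\subset\alg{p}$ be a prime minimal over $\alg{a}$. It is admissible, and its height is at most $2d^2+1$ by Krull's theorem. Since $T$ is a complete local domain, \eqref{equ:dimT} gives $\dim T/\alg{P}\geq\dim R$. By Lemma \ref{lem:finite} the ring $T/\alg{P}$ is finite over $R$. So $R\to T/\alg{P}$ is injective.
\end{proof}

\subsection{The Universal Family}\label{sec:family}

\begin{prop}\label{prop:family}
There is exactly one admissible prime $\alg{P}$ with $\alg{P}\cap R=0$. The ring $Z=T/\alg{P}$ is free of rank $\mu$ over $R$. The characteristic polynomial of $\frac1d\tr\Psi\in Z$ is $P_t(c,d\hbar)$.
\end{prop}
\begin{proof}
We first evaluate $T$ and $\TT$ on the matrices $\rho_p(x^i)$. In a power series in the entries of the $X^i$, substitute $X^i=x^i\cdot1+Y^i$. Apply $p$ to the coefficients, which lie in $S[[x]]$. Then put $Y^i=\rho_p(x^i)-p(x^i)$, which is divisible by $\hbar$. This gives homomorphisms
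\[
\vartheta_p:T\to\Omega[[\hbar]],\qquad\TT\to\Mat_d(\Omega[[\hbar]]).
\]
Modulo any power of $\hbar$, both these maps and $\rho_p$ have images finite over $R$. By Lemma \ref{lem:unique} the induced representation of $\cF$ is $\rho_p$. So $\ker\vartheta_p$ is admissible and meets $R$ in $0$.

Let $\alg{P}$ be any admissible prime with $\alg{P}\cap R=0$. Since $T/\alg{P}$ is finite over $R$, it has $R$-embeddings into the algebraic closure of $\Omega((\hbar))$, and each of them takes values in some $\Omega[[\hbar^{1/N}]]$. By \eqref{equ:lattice} and Lemmas \ref{lem:morse} and \ref{lem:unique}, each of them is induced by some $\vartheta_p$. The Galois group of $\Omega$ over $\Frac S$ permutes these embeddings, and it acts transitively on the points $p$ because $C$ is a domain. Hence all $\vartheta_p$ occur. It follows that $\alg{P}$ is unique, that $Z$ has generic rank $\mu$, and that the characteristic polynomial is $\prod_p(c-c_p(d\hbar))$.

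It remains to prove freeness. Put $b^i=\frac1d\tr X^i$. We show that the map
\[
R'=\CC[[\epsilon,\hbar,b^1,b^2,b^3]]\to Z
\]
is an isomorphism. A prime of $Z$ minimal over $\hbar$ lies over $\hbar R$, by dimension. It is therefore the kernel of the reduction modulo $\hbar$ of some $\vartheta_p$. All these reductions factor as the restriction to scalar matrices $Z\to C$, followed by an injection $p$. So there is only one such prime $\alg{q}$, and $R'/\hbar\cong Z/\alg{q}=C$. Consequently $Z$ is finite over $R'$, and $R'\subset Z$ by dimension.

The ring $Z_{\alg{q}}$ is free of rank $\mu$ over the discrete valuation ring $R_{(\hbar)}$. Its residue field $\Frac C$ has degree $\mu$ over $\Frac S$. Hence $Z_{\alg{q}}/\hbar=\Frac C$, so $Z_{\alg{q}}$ has rank one over $R'_{(\hbar)}$. Thus $R'\subset Z$ is finite and birational, and $Z=R'$ because $R'$ is normal. A regular local ring that is a finite extension of the regular local ring $R$ is free over it.
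\end{proof}

Taking $d=1$ shows that $P_t\in S[[s]][c]$, as promised.

\subsection{Proof of Theorem \ref{thm:orbit}}
Set $t=0$ and $\hbar=\epsilon$ in $Z$. The result is free of rank $\mu$ over $\CC[[\epsilon]]$, so it has $\mu$ points over $K$, counted with multiplicity. Composing a point with $\tr:\bA\to Z$ gives a linear map $\chi:A\to\CC[[\epsilon^{1/N}]]$. We have $\chi(1)=d$, and $\chi$ satisfies all trace identities of $d\times d$ matrices, because $\tr\rho_p$ does. In characteristic zero, such a map is the character of a semisimple representation $\rho$ on $K^d$ \cite{Ro}.

The trace form on the $K$-span of $\rho(A)$ is nondegenerate. Pairing with a basis chosen in $\rho(A)$ shows that $\rho(A)$ is finite over $\CC[[\epsilon]]$. So $\rho$ preserves a lattice and is a module at $0$. These are the modules $V_{d,j}$. The identity $\tr(\Psi a)=\frac1d\tr(\Psi)\tr(a)$ holds in $Z$, so $\Psi$ acts on $V_{d,j}$ by a scalar. Proposition \ref{prop:family} now gives (2). If $V$ is simple, then $\alg{p}_V\supset\alg{P}$ by Propositions \ref{prop:deform} and \ref{prop:family}. So $V$ has the same character as some $V_{d,j}$, which gives (1).

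For (3), take $N$ with $c\in\CC[[\epsilon^{1/N}]]$ and put $B_N=(A\otimes\CC[[\epsilon^{1/N}]])/(\Psi-c)$. This is a flat deformation of $\cO/(f_0)$, which is a normal domain of dimension two. Let $I$ be a nonzero proper ideal of $A_c$, and enlarge $N$ so that $I_N=I\cap B_N\neq0$. The ideal $I_N$ is saturated with respect to $\epsilon^{1/N}$, so its reduction is a nonzero Poisson ideal of $\cO/(f_0)$. The minimal primes of this reduction are Poisson ideals of dimension at most one. The bracket vanishes modulo such a prime, so the prime is the maximal ideal. Hence $B_N/I_N$ has finite rank, and it gives a module at $0$ with $\Psi=c$. Conversely, the annihilator of such a module is a nonzero proper ideal of the infinite dimensional algebra $A_c$. A module of least dimension with $\Psi=c$ is simple, so (3) follows from (1) and (2).

For (4), note that the proof of (1) and (2) applies equally to the specialization $t=\epsilon^Ma$. It suffices to make all the $c_{d,j}$ distinct, since then the $V_{d,j}$ are pairwise nonisomorphic and, by (1), simple. Let $\Omega_0$ be an algebraic closure of $\Frac\CC[[t]]$. The critical values of $f_0-\sum t_ix^i$ in $\Omega_0$ are distinct, because their $t$-gradients are minus the critical points. By Hensel's lemma we may regard the roots $c_p(s)$ of $P_t$ as elements of $\Omega_0[[\epsilon,s]]$ with distinct constant terms. By \eqref{equ:hess}, the series $c_p(d\epsilon)$ are then pairwise distinct for all $p$ and all $d\geq 1$. So for $d\neq d'$ the discriminant of $P_t(c,d\epsilon)P_t(c,d'\epsilon)$ is a nonzero element of $S$. Each of these countably many series stays nonzero under $t=\epsilon^Ma$ if $a$ avoids a hypersurface. \qed

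\section{The Proof up to Dimension Four}

We prove the first part of Theorem \ref{thm:four}, over any algebraically closed $k\supset\CC$. Call a Poisson structure $\pi$ on $k[[x]]$ with $\pi(0)=0$ \emph{good} if $A_\pi$ maps to a commutative ring in which $\hbar$ is not nilpotent. By (K3) this does not depend on the coordinates. By section \ref{sec:rel}, the abelianization of $A_\pi$ is
\[
k[[x,\hbar]]/(\hbar\bar q^{ij}),
\]
where the bar denotes the commutative image. If $\pi$ is good, this ring has a quotient which is a one dimensional domain with $\hbar\neq0$. Its normalization is $k[[\hbar^{1/N}]]$, so we get a character. It therefore suffices to show that $\pi$ is good whenever $n\leq4$.

\subsection{Weights}
Assign nonnegative weights to the coordinates, and the opposite weights to the $\partial_i$. We write $\wt$ for the least weight of a monomial occurring in a tensor.

\begin{lemma}\label{lem:weights}
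Suppose that $\pi(0)=0$ and $\wt\pi\geq0$, and let $\pi_0$ be the part of weight zero. If all but at most two of the coordinates of weight zero are Casimirs of $\pi_0$, then $\pi$ is good.
\end{lemma}
\begin{proof}
No graph operator lowers the weight. So the series of positive weight form an ideal of $A_\pi$. The quotient $A_0$ is also the weight zero subalgebra of $A_{\pi_0}$. Casimir coordinates are central, so at most one pair $y,z$ of generators of $A_0$ fails to commute. If there is no such pair we are done. Otherwise write $[y,z]_\star=\hbar^lG$ with $G$ not divisible by $\hbar$. The trace (K4) of $A_{\pi_0}$ kills $G$, so $G$ has no constant term. The abelianization of $A_0$ is thus a power series ring modulo $\hbar^l\bar G$, where $\bar G$ is a nonunit prime to $\hbar$. In this ring $\hbar$ is not nilpotent.
\end{proof}

\subsection{Passing to a Generic Zero}\label{sec:generic}
Let $\alg{z}\subset\cO=k[[x]]$ be the ideal generated by the $\pi^{ij}$, and let $I$ be a prime minimal over it. Let $L$ be an algebraic closure of $\Frac(\cO/I)$. Taylor expansion at the generic point of $I$ is a map $\cO\to L[[\xi]]$, and it induces a homomorphism of Kontsevich algebras. So it suffices to show that the expansion of $\pi$ is good.

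By the Jacobian criterion, a minimal set of generators of $I\cO_I$ is part of a coordinate system of $L[[\xi]]$. Their differentials span a subspace $\alg{n}$ of the isotropy Lie algebra $\alg{g}=(\xi)/(\xi)^2$, and $[\alg{g},\alg{g}]\subset\alg{n}$. The modular vector field
\[
m=\sum_{i,j}(\partial_j\pi^{ij})\,\partial_i
\]
preserves $\pi$, hence $\alg{z}$, hence also $I$, since the characteristic is zero. Its value at a zero is the linear form $\tr\circ\ad$ on $\alg{g}$. This form therefore vanishes on $\alg{n}$, and we conclude that
\begin{equation}\label{equ:unimod}
\alg{n}\text{ is a unimodular Lie algebra.}
\end{equation}

We distinguish cases by the height of $I$. If $I=0$, then $\pi=0$.

If $I=(a)$, take $a$ and $n-1$ of the $\xi^i$ as coordinates. Give $a$ weight one and the others weight zero. Then $\wt\pi\geq0$ and $\pi_0=a\partial_a\wedge v$, where $v$ is a vector field in the other coordinates. Its coefficients come from the elements $\{a,x^i\}/a$ of $\cO$, so either $v=0$ or $v(0)\neq0$. In the second case we make $v$ a coordinate vector field. In both cases Lemma \ref{lem:weights} applies.

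If $I$ has height two, then $\alg{n}$ is abelian by \eqref{equ:unimod}. This means that $\{I,I\}\subset I^2\cO_I$. Give the two generators weight one and the remaining $n-2\leq2$ coordinates weight zero. Again Lemma \ref{lem:weights} applies.

If $I$ has height three and $n=3$, we use Theorem \ref{thm:orbit} with $d=1$. This settles $n\leq3$. Two cases remain, both with $n=4$.

\subsection{A Curve of Zeros}\label{sec:curve}
Let $I$ have height three. Choose a coordinate $w\notin I$, identify $L$ with the field of Puiseux series in $w$, and parametrize the curve by $w$. Expansion in the other three directions embeds $\cO$ in $L[[x,y,z]]$, and
\[
\pi=\sigma+\partial_w\wedge\eta .
\]
Here $\sigma$ is a bivector field and $\eta=\{w,\cdot\}$ is a vector field in $x,y,z$, and both vanish at the origin. Expanding the coefficients in $w$ as well recovers the Taylor series of section \ref{sec:generic}, in other coordinates. We give $L$ weight zero and use coordinate changes with coefficients in $L$.

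Let $\alpha=\sigma^{yz}dx+\sigma^{zx}dy+\sigma^{xy}dz$. By \eqref{equ:unimod} its linear part is closed. If this part is zero, Lemma \ref{lem:weights} applies with weights $(1,1,1)$. Otherwise the weights $\nu=(1,1,1)$ for $x,y,z$ satisfy
\begin{equation}\label{equ:state}
\wt\eta\geq0,\qquad\alpha=d\phi+(\text{terms of weight}>2),\qquad|\nu|>2 ,
\end{equation}
where $\phi\neq0$ is homogeneous of weight $2$ and $|\nu|$ is the sum of the weights. Under \eqref{equ:state} the leading part of $\pi$ is the Jacobian bracket $\sigma_\phi$ of $\phi$, which has weight $2-|\nu|<0$. Weighted homogeneous coordinate changes preserve \eqref{equ:state}, since their dependence on $w$ only adds terms of nonnegative weight to $\sigma$.

\emph{Suppose first that $\phi$ has an isolated singularity.} As $\phi$ has weight different from $|\nu|$, every Poisson vector field of $\sigma_\phi$ is Hamiltonian \cite{Pi}. We use this to construct a Casimir of $\pi$ of the form $W=w+(\text{positive weight})$, starting from $W=w$. Suppose that $\{W,\cdot\}$ has nonnegative weight. Its leading part preserves $\sigma_\phi$, and it kills $w$ because $\{W,W\}=0$. So it is the $\sigma_\phi$-Hamiltonian field of some $g$ of positive weight. Replacing $W$ by $W-g$ raises the weight of $\{W,\cdot\}$, and this process converges. Now take $W$, minus its value at the generic point, as the fourth coordinate. It is central for the star product, and the quotient by it is the Kontsevich algebra of a three dimensional Poisson structure vanishing at $0$. So $\pi$ is good.

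\emph{Suppose next that the singularity is not isolated.} We claim that, up to homogeneous coordinate changes and a factor, we are always in one of the following situations.
\[
\begin{array}{l|l|l|l}
\phi&\nu&\text{range}&\text{singular locus}\\ \hline
xy&(1,1,\tau)&0<\tau\leq1&x=y=0\\
z^2&(\tau,\tau,1)&1/2<\tau\leq1&z=0\\
z^2+x^2y&(1-\tau/2,\tau,1)&0<\tau\leq2/3&x=z=0\\
z^2+x^3&(2/3,\tau,1)&1/3<\tau\leq2/3&x=z=0
\end{array}
\]
This is true at the start, with $\tau=1$. Decrease $\tau$ until a further monomial of $\alpha$ reaches weight $2$, or until the range ends.

The inequality $\wt\eta\geq0$ persists. Otherwise, consider $\tau$ just below the value at which it is first lost. There the leading part $\eta_0$ has weight between $\wt\sigma_\phi$ and $0$. Since $[\eta,\pi]=0$, it preserves $\sigma_\phi$, and so it is tangent to the singular locus of $\phi$. But the monomial vector fields whose weight turns negative within the range are, row by row, among
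\[
z^j\partial_x,\ z^j\partial_y;\qquad x^iy^j\partial_z;\qquad y^j\partial_x,\ y^j\partial_z;\qquad y^j\partial_x,\ y^j\partial_z .
\]
No nonzero combination of these is tangent to the singular locus.

Suppose that we stop inside the range. The new leading part $\alpha_0$ satisfies $\alpha_0\wedge d\alpha_0=0$. Put $\phi'=\frac12\iota_E\alpha_0$, where $E$ is the weighted Euler field. The monomials of $\phi'-\phi$ are, row by row, among
\[
xz^j,\ yz^j,\ z^l;\qquad\text{cubics in }x,y;\qquad zy^i,\ xy^j,\ y^l;\qquad zy^2,\ y^4,\ xy^3,\ y^5 .
\]
Complete the squares, or in the second row factor the cubic. Then $\phi'$ either has an isolated singularity of type $A$, $D$ or $E$, or is again in the table.

Moreover $\alpha_0=d\phi'$. In the second row $\alpha_0=2z\,dz+\beta$, where $\beta$ is a form in $x,y$, and integrability gives $d\beta=0$. In the other rows, contracting $\alpha_0\wedge d\alpha_0=0$ with $E$ shows that $\alpha_0/\phi'$ is closed. It has weight zero and simple poles. So it is a linear combination of the logarithmic differentials of the factors of $\phi'$. If $\phi'$ is irreducible, this gives the assertion. The only other case is $\phi'=xy$, where we compare linear terms. Thus \eqref{equ:state} holds again and we can repeat the step.

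If an isolated singularity is never reached, then $\tau$ tends to the lower end of its range, where $|\nu|=2$. The coordinate changes converge, since they add higher and higher powers of the variable of weight $\tau$. Each of them preserves the weight inequalities of the earlier steps. In the limit $\wt\pi\geq0$, and only $w$ and at most one other coordinate have weight zero. So $\pi$ is good by Lemma \ref{lem:weights}.

\subsection{An Isolated Zero}
Finally let $B=\cO/\alg{z}$ be finite dimensional, with $n=4$. By \eqref{equ:unimod} we have $m(0)=0$. If $\alg{g}$ is abelian, Lemma \ref{lem:weights} applies with all weights equal to one. Assume that it is not.

Abelianize \eqref{equ:syz} and divide by $\hbar$. This gives four relations $\Theta\bar q=0$ among the six series $\bar q^{ij}\in k[[x,\hbar]]$. The formula $[dx^i,dx^j]=d\pi^{ij}$ makes $B^4$ a Lie algebra over $B$. By our choice of $\theta$, the reduction of $\Theta$ to $B$ is, up to sign, its Chevalley--Eilenberg differential $\mathsf{d}$ on 2-cochains. On 3-cochains $\mathsf{d}$ is multiplication by $-m$. So for a 1-cochain $v$ and a 2-cochain $\beta$,
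\[
v\wedge\mathsf{d}\beta=(\mathsf{d}v+m\wedge v)\wedge\beta .
\]
Thus, over $B$, the matrix $\Theta$ is equivalent to the matrix of
\begin{equation}\label{equ:twisted}
a\wedge b\mapsto[a,b]-m(a)b+m(b)a .
\end{equation}
In particular its rank at the origin is $\dim[\alg{g},\alg{g}]$.

If this rank is at least two, the ideal $(\bar q)$ has four generators. Then $k[[x,\hbar]]/(\bar q)$ has positive dimension, while its reduction $B$ modulo $\hbar$ has dimension zero. So $\pi$ is good.

Suppose that the rank is one and that $\pi$ is not good. By row and column operations, $\Theta$ becomes $\mathrm{diag}(1,\Theta')$, and $(\bar q)$ has five generators, among which the rows of $\Theta'$ are relations. These generators cut out a finite dimensional ring, so they form a regular sequence. Hence the entries of $\Theta'$ lie in $(\bar q)$ and vanish in $B$. By \eqref{equ:twisted}, we have over $B$
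\begin{equation}\label{equ:rankone}
[a,b]=\omega(a,b)\zeta+m(a)b-m(b)a
\end{equation}
for a bivector $\omega$ and a covector $\zeta$, both nonzero at the origin. Equivalently, for every vector field $v$,
\begin{equation}\label{equ:vpi}
v(\pi)\equiv\zeta(v)\,\omega+m\wedge v\mod\alg{z},
\end{equation}
where $v(\pi)$ has the components $v(\pi^{ij})$.

Taking the trace in \eqref{equ:rankone} gives $\iota_\zeta\omega=2m$. The Jacobi identity then reads $3(m\wedge\omega)\zeta=0$. So $m\wedge\omega=0$ and $\iota_\zeta(\omega\wedge\omega)=0$, whence $\omega\wedge\omega=0$. Therefore $\omega=v_1\wedge v_2$ over $B$, the vector $m$ is a combination of $v_1$ and $v_2$, and $\zeta(v_1)$ lies in the proper ideal
\[
\alg{b}=\alg{z}+(m^1,\dots,m^4).
\]

Since $\alg{g}$ is unimodular and $\dim[\alg{g},\alg{g}]=1$, it is the sum of a Heisenberg algebra and a line. So we may assume that the coordinates were chosen with $\pi^{12}=x^4$ and $\omega(0)=\partial_1\wedge\partial_2$. We claim that
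\begin{equation}\label{equ:b}
\alg{b}=\alg{z}+\partial_1\alg{z}+\partial_2\alg{z}+\partial_3\alg{z}.
\end{equation}
The $12$-component of \eqref{equ:vpi} shows that $\zeta(\partial_i)\in\alg{b}$ for $i\leq3$, which gives one inclusion. Modulo the right side of \eqref{equ:b} we have $m\wedge\partial_i=-\zeta(\partial_i)\omega$ for $i\leq3$. For $i=3$, the $12$-component gives $\zeta(\partial_3)=0$, so $m=m^3\partial_3$. For $i=1$ it then gives $\zeta(\partial_1)=0$, so $m=0$. This proves \eqref{equ:b}.

By \eqref{equ:vpi}, $v_1(\pi)$ is congruent modulo $\alg{z}$ to $\omega$ times an element of $\alg{b}$. In particular $v_1(x^4)\in\alg{b}$. Put $v=v_1-v_1(x^4)\partial_4$. Then $v(0)\neq0$, and $v(\pi)$ is a multiple of $\omega$ modulo $\alg{z}+\alg{b}^2$. Its $12$-component is $v(x^4)=0$, so
\[
v(\alg{z})\subset\alg{z}+\alg{b}^2 .
\]
For $i\leq3$ the field $[v,\partial_i]$ is a combination of $\partial_1,\partial_2,\partial_3$. Hence
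\[
v(\partial_i\alg{z})\subset\partial_i(\alg{z}+\alg{b}^2)+[v,\partial_i]\alg{z}\subset\alg{b}.
\]
By \eqref{equ:b}, $v$ preserves $\alg{b}$. It then preserves the radical of $\alg{b}$, which is the maximal ideal. This contradicts $v(0)\neq0$, and the first part of Theorem \ref{thm:four} is proven.

\section{Dimension Five and Higher}

We use Willwacher's construction \cite{W}. Let $\pi_{\mathrm{lin}}$ be the linear Poisson structure on $(\alg{sl}_2^*)^l$, and let $C_i=h^2+4e_+e_-$ be the Casimir of the $i$-th factor. Add two coordinates $y,z$. For a polynomial $G$ in $C_1,\dots,C_l$ and $\epsilon$ which vanishes when all $C_i=0$, put
\[
\pi_\epsilon=\pi_{\mathrm{lin}}+G\,\partial_y\wedge\partial_z .
\]

\begin{lemma}\label{lem:dioph}
The Kontsevich product of $\pi_\epsilon$ has a module at $0$ if and only if there are positive integers $d_i$ such that $G$ vanishes at $C_i=d_i^2\epsilon^2$.
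\end{lemma}
\begin{proof}
No coefficient of $\pi_\epsilon$ depends on $y$ or $z$. So both edges of a vertex carrying $G$ must end on the arguments. It follows that the coordinates of $(\alg{sl}_2^*)^l$ multiply as for $\pi_{\mathrm{lin}}$ and commute with $y$ and $z$.

A graph contributing to $[y,z]_\star$ has exactly one vertex carrying $G$, and no other vertex has an edge to the arguments. Use the symmetry group of the configuration space to fix this vertex. The weight then factors into the integral over the two boundary points, which does not depend on the graph, and the weight with which the remaining graph occurs in $\cD(G)$. Hence
\[
[y,z]_\star=\epsilon\,\cD(G),
\]
where $\cD$ is the Duflo map of $\alg{sl}_2^l$.

On a simple module, $\cD(C_i)$ acts by $d_i^2\epsilon^2$ for some $d_i\geq1$. The commutator $[y,z]_\star$ is then a scalar of trace zero, which gives the condition. Conversely, take the tensor product of the irreducible representations of dimensions $d_i$, scaled by $\epsilon$, and let $y$ and $z$ act by zero. This satisfies the relations of section \ref{sec:rel}.
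\end{proof}

For $l=1$ and $G=C_1$ there is no module. Adding Casimir coordinates does not change this, and Theorem \ref{thm:four} follows.

For an integer polynomial $H$ of degree $e$, take
\[
G=C_1\,\epsilon^{2e}H(C_1/\epsilon^2,\dots,C_l/\epsilon^2).
\]
A module exists if and only if $H(d_1^2,\dots,d_l^2)=0$ has a solution in positive integers. Every integer has the form $a^2+b^2-c^2$ with $a,b,c$ positive, so every Diophantine equation can be put in this shape. The solvability of Diophantine equations is undecidable \cite{Mat}. This proves Theorem \ref{thm:undec}.

\appendix

\section{Changes of Coordinates}\label{app:coord}
We recall why (K3) holds. Linear changes preserve the graph formulas. Any change tangent to the identity is $\exp(v)$ for a vector field $v$ vanishing to second order. Let $f$ be a Casimir, and put $\pi_\tau=\exp(\tau v)\pi$ and $f_\tau=\exp(\tau v)f$. Let $U^\tau$ be the formality morphism twisted by $\hbar\pi_\tau$, and put $V_\tau=U_1^\tau(v)$. The $L_\infty$ relations for the arguments $(v)$ and $(v,f_\tau)$ give
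\[
\frac{d}{d\tau}\star_\tau=[V_\tau,\star_\tau],\qquad\frac{d}{d\tau}U^\tau_1(f_\tau)=V_\tau\bigl(U_1^\tau(f_\tau)\bigr).
\]
In the second relation we used that $[\pi_\tau,f_\tau]=0$, and that $U_2^\tau(v,f_\tau)=0$ for degree reasons. The operator $V_\tau$ raises the total degree in $x$ and $\hbar$. So its flow up to $\tau=1$ converges, and this flow is the required isomorphism.

\section{Existence of a First Integral}\label{app:malgrange}
We give Malgrange's argument \cite{Mal} for \eqref{equ:jac}, to show that the parameter $\epsilon$ causes no difficulty. The form $\alpha=\pi_\epsilon^{23}dx^1+\pi_\epsilon^{31}dx^2+\pi_\epsilon^{12}dx^3$ satisfies $\alpha\wedge d\alpha=0$. Its coefficients form a regular sequence, so any 2-form killed by $\alpha\wedge$ is of the form $\alpha\wedge\gamma$.

We construct a series of 1-forms $a=\alpha+\tau a_1+\cdots$ for which $\Gamma=da-a\wedge\partial_\tau a$ vanishes. For any $a$ one has
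\[
d\Gamma=a\wedge\partial_\tau\Gamma-\Gamma\wedge\partial_\tau a .
\]
Suppose that $\Gamma=\tau^j\Gamma_j+O(\tau^{j+1})$. Then $\alpha\wedge\Gamma_j=0$. This follows from the identity above if $j\geq1$, and from integrability if $j=0$. So $\Gamma_j=\alpha\wedge\gamma$, and adding $\tau^{j+1}\gamma/(j+1)$ to $a$ removes this term.

Once $\Gamma=0$, the vector fields $\partial_i-a(\partial_i)\partial_\tau$ commute. They have a common first integral $\Phi(\tau,x)$ with $\Phi(\tau,0)=\tau$. Then $f=\Phi(0,x)$ and $u=1/\partial_\tau\Phi(0,x)$ satisfy $\alpha=u\,df$.

\begin{thebibliography}{99}

\bibitem{Ar} V.~I.~Arnold, \emph{Normal forms of functions near degenerate critical points, the Weyl groups $A_k$, $D_k$, $E_k$ and Lagrangian singularities}, Funct. Anal. Appl. 6 (1972).

\bibitem{Art} M.~Artin, \emph{On Azumaya algebras and finite dimensional representations of rings}, J. Algebra 11 (1969).

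\bibitem{Ba} V.~V.~Bavula, \emph{Generalized Weyl algebras and their representations}, St. Petersburg Math. J. 4 (1993).

\bibitem{CF1} A.~S.~Cattaneo and G.~Felder, \emph{Coisotropic submanifolds in Poisson geometry and branes in the Poisson sigma model}, Lett. Math. Phys. 69 (2004).

\bibitem{CF2} A.~S.~Cattaneo and G.~Felder, \emph{Relative formality theorem and quantisation of coisotropic submanifolds}, Adv. Math. 208 (2007).

\bibitem{CMPS} A.~Cazzaniga, A.~Morrison, B.~Pym and B.~Szendr\H{o}i, \emph{Motivic Donaldson--Thomas invariants of some quantized threefolds}, J. Noncommut. Geom. 11 (2017).

\bibitem{CBH} W.~Crawley-Boevey and M.~P.~Holland, \emph{Noncommutative deformations of Kleinian singularities}, Duke Math. J. 92 (1998).

\bibitem{EG} P.~Etingof and V.~Ginzburg, \emph{Noncommutative del Pezzo surfaces and Calabi--Yau algebras}, J. Eur. Math. Soc. 12 (2010).

\bibitem{ES} P.~Etingof and T.~Schedler, \emph{Poisson traces and $D$-modules on Poisson varieties}, Geom. Funct. Anal. 20 (2010).

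\bibitem{Ho} T.~J.~Hodges, \emph{Noncommutative deformations of type-$A$ Kleinian singularities}, J. Algebra 161 (1993).

\bibitem{K} M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

\bibitem{LMPZ} S.~Lapointe, M.~Matviichuk, B.~Pym and B.~Zupan, \emph{Weighted blowups and 3d Poisson desingularizations}, preprint.

\bibitem{Mal} B.~Malgrange, \emph{Frobenius avec singularit\'es, I. Codimension un}, Publ. Math. IH\'ES 46 (1976).

\bibitem{Mat} Yu.~Matiyasevich, \emph{Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{Pi} A.~Pichereau, \emph{Poisson (co)homology and isolated singularities}, J. Algebra 299 (2006).

\bibitem{Po} A.~Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. 84 (1997).

\bibitem{Pr} C.~Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem{Ro} R.~Rouquier, \emph{Caract\'erisation des caract\`eres et pseudo-caract\`eres}, J. Algebra 180 (1996).

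\bibitem{Sh} B.~Shoikhet, \emph{A proof of the Tsygan formality conjecture for chains}, Adv. Math. 179 (2003).

\bibitem{We} A.~Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983).

\bibitem{W} T.~Willwacher, \emph{A counterexample to the quantizability of modules}, Lett. Math. Phys. 81 (2007), arXiv:0706.0970.

\end{thebibliography}
\end{document}
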